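\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{mainresult}{Theorem}
\newtheorem{maincor}[mainresult]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathcal F}
\newcommand{\Lie}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\cV}{\mathcal V}
\newcommand{\fg}{\mathfrak g}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\II}{\mathrm{II}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
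\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Div}{Div}

\title{The Ricci flow as the renormalization group flow\\ of lattice non-linear sigma models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Friedan predicted that the target metric of a two-dimensional non-linear sigma model runs with the scale according to the Ricci flow. We prove this for the nearest-neighbour lattice model with an arbitrary compact homogeneous target, in the full Gibbs measure and up to the first singularity of the flow. As $\beta\to\infty$, the block spins over squares of side $e^{\beta t}$ converge to the Brownian motion of the evolving metric $g_t$. This gives the leading-logarithm two-point functions of the $O(N)$, $SU(N)$ principal chiral and $\mathbb{CP}^{N-1}$ models for all $N$, and a lower bound on the correlation length with the predicted exponential rate. The fluctuations at each scale are bounded from above by a non-linear infrared bound and from below by Ward identities. The two bounds meet along the Ricci flow.
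\end{abstract}

\tableofcontents

\section{Introduction}

The non-linear sigma model in two dimensions is the simplest relative of four-dimensional Yang--Mills theory, and the main reason is asymptotic freedom. Polyakov \cite{Po75}, see also \cite{BZ76}, found that the inverse coupling $\beta$ of the $O(N)$ model is reduced at distance $L$ to $\beta-\frac{N-2}{2\pi}\log L$. Friedan \cite{Fr85} explained the geometry behind this formula. For a general target manifold $M$ the coupling constant is a Riemannian metric $\beta g_0$. At distance $L=e^{\beta t}$ it should be replaced by $\beta g_t$, where
\begin{equation}\label{ricci}
\partial_t g_t=-\frac1{2\pi}\Ric(g_t).
\end{equation}
This is the Ricci flow. In this paper we derive it from the lattice Gibbs measure.

Equation \eqref{ricci} has been established at first order in formal perturbation theory, see \cite{CDDR}. For the $O(N)$ model, the renormalization group was controlled perturbatively in \cite{MR89} and in a hierarchical approximation in \cite{GK86}, and the Gaussian limit at fixed lattice distances was proved in \cite{AGS25}. The classical route beyond perturbation theory is the method of Ba{\l}aban. Its variational problem \cite{Ba85} was studied for sigma models by Goswami \cite{Go22} and by Dybalski, Stottmeister and Tanimoto \cite{DST24}. The latter paper is our starting point. It treats one block averaging step for $M=SU(2)$ in the small field region, and leaves open the iteration of the step and the flow of the coupling constant.

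For spheres there has been major progress recently. Exponential decay at all temperatures for $N\ge3$ was obtained by OpenAI \cite{OA1} and by Ding, Huang and Yang \cite{DHY26}. Further manuscripts of OpenAI determine the asymptotics of the mass of the $O(4)$ model \cite{OA2,OA3} and construct the continuum limit of the $O(3)$ model \cite{OA4}. For these two targets they go well beyond the leading order considered here. On a round sphere, however, the metric is a single number. We know of no non-perturbative derivation of \eqref{ricci} in which the metric changes its shape, nor of the one-loop flow for all $N$ in the $O(N)$, principal chiral or $\mathbb{CP}^{N-1}$ lattice models. Our theorem covers every compact homogeneous space with every invariant metric. It does not use the works just cited.

Let us outline the proof. We use the averaging map of \cite{DST24}, an arithmetic mean followed by a projection onto $M$, with two changes. The embedding of $M$ follows the running metric, and the blocks have side $e^{h\beta}$, where $h$ is small and fixed. The scale $e^{\beta T}$ is then reached in $T/h$ steps, a number independent of $\beta$. We take $\beta\to\infty$ first and $h\to0$ afterwards. In the first limit block averages become conditional expectations. The problem is to show that the block spin $B_j$, conditioned on the next scale, has covariance $\frac h{2\pi}g_{jh}^{-1}+o(h)$. We never compute an effective action, and there is no decomposition into small and large fields.

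The upper bound on this covariance comes from reflection positivity. We extend the infrared bound of Fr\"ohlich, Simon and Spencer \cite{FSS76}, with its sharp constant, from linear to non-linear functions of a row of spins. Used in both lattice directions, it becomes a Poincar\'e inequality
\begin{equation}\label{intro-P}
\Var\big(f(B_j)\,\big|\,\text{next scale}\big)\le\frac h{2\pi}\,\E\big[\Gamma_j(df,df)\,\big|\,\text{next scale}\big].
\end{equation}
The tensor $\Gamma_j$ is computed by the chain rule. By the Gauss equation, each projection adds a multiple of the Ricci tensor to it. The corresponding inequality for heat kernels along a Ricci flow is due to Hein and Naber \cite{HN14}.

The lower bound comes from Mermin's inequality \cite{Me67}: fluctuations are large if slow rotations of the spins are cheap. We lower the cost of a rotation by adding, as in homogenization theory, a configuration-dependent corrector at each finer scale. After summation over a basis $X_b$ of Killing fields, the gain per step is $\frac h{2\pi}\sum_b|\nabla X_b|^2$. By Bochner's formula this is $\frac h{2\pi}\sum_b\Ric(X_b,X_b)$. The two bounds therefore have the same trace, which forces them to agree. The closest earlier argument for this half of the proof is the preliminary estimate in \cite{OA2}, where Ward identities give a one-sided bound on the stiffness of the $O(4)$ model with the one-loop coefficient.

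Several questions remain. We obtain neither an upper bound on the exponential correlation length nor a continuum limit. For a non-homogeneous target the lattice generates a potential on $M$, which would have to be tuned away. It would also be interesting to identify the limit after a singularity at which only a part of $M$ collapses.

Subsection \ref{setting} contains the statements. In Section \ref{prep} we derive the consequences of reflection positivity and set up the limit $\beta\to\infty$. Section \ref{geom} contains the geometric computations and the second variation formula. In Section \ref{anal} we carry out the iteration and prove the two bounds on which it rests. Two estimates on sums over momentum shells are deferred to Appendix \ref{app}.

\bigskip
\noindent\textbf{Notation}
\begin{enumerate}
\item If $A$ is a function of the configuration, $A(x)$ is its translate by $x\in\Z^2$. Its spectral measure on $[-\pi,\pi]^2$ is defined by $\la\bar A\,A(x)\ra=\int e^{ipx}\sigma_A(dp)$.
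\item A function $\mathsf m(p)$ acts as a multiplier: $\mathsf mA=\sum_z\check{\mathsf m}(-z)A(z)$, where $\check{\mathsf m}(x)=\int\mathsf m(p)e^{ipx}\frac{dp}{4\pi^2}$. We say that $A$ has spectrum in a set if, for every configuration, the Fourier transform of $x\mapsto A(x)$ is supported there.
\item We fix a smooth, radial, radially non-increasing function $\varphi$, equal to $1$ for $|p|\le1$ and to $0$ for $|p|\ge2$. We put $\Phi_s(p)=\varphi(e^{\beta s}p)$.
\item We write $\theta=p/|p|$. The measure $d\theta$ on the unit circle has mass one, and $\bar\kappa=\int\kappa\,d\theta$.
\item The Lie algebra $\fg$ of the symmetry group has an invariant scalar product and an orthonormal basis $X_b$. For $X\in\fg$, $\Lie^X_y$ is the derivative along $U(y)\mapsto e^{sX}U(y)$. We put $\Lie_y^b=\Lie_y^{X_b}$ and $\Lie_y=(\Lie^b_y)_b$.
\item The norm $|\cdot|$ of a tensor is the Euclidean one. For a quadratic form $Q$ on $\fg^2=\R^2\otimes\fg$ we put $\Tr Q=\frac12\sum_{\mu,b}Q(e_\mu\otimes X_b)$. The usual trace is denoted $\tr$.
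\item Constants never depend on $\beta$. In estimates in terms of the step size $h$, the constants $C$ and those implicit in $O(\cdot)$ are deterministic and independent of $h$ and of the step $j$. Constants $C_h$, exponents in $\beta^C$, and constants in exponentially small bounds may depend on $h$ and on the observables involved.
\end{enumerate}

\subsection{The setting and results}\label{setting}

Let $G\subset SO(D)$ be a closed connected group and $M\subset\R^D$ an orbit of positive dimension. Let $g_0$ be the induced metric and $dm$ the invariant probability measure on $M$. By a theorem of Moore \cite{Mo76}, every homogeneous space of a compact Lie group, with any invariant metric, embeds isometrically and equivariantly into an orthogonal representation. Thus $(M,g_0)$ is an arbitrary compact connected Riemannian homogeneous space.

On the torus $(\Z/n\Z)^2$, $n$ even, consider the probability measure proportional to
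\begin{equation}\label{action}
e^{-\beta\mathcal A(U)}\prod_xdm(U(x)),\qquad\mathcal A(U)=\frac12\sum_x\sum_{\mu=1,2}|U(x)-U(x+e_\mu)|^2.
\end{equation}
For each $\beta$ let $\la\,\cdot\,\ra=\la\,\cdot\,\ra_\beta$ be any weak limit point of these measures as $n\to\infty$. It is invariant under $G$ and under the symmetries of $\Z^2$.

Let $g_t$, $0\le t<T_*\le\infty$, be the maximal solution of \eqref{ricci}. It consists of invariant metrics. Define the heat propagator by
\[
\partial_tP_{s,t}=\frac1{4\pi}\Delta_{g_t}P_{s,t},\qquad P_{s,s}=1,\qquad0\le s\le t<T_*.
\]
The \emph{Brownian motion of the Ricci flow}, cf.\ \cite{ACT08}, is the $M$-valued process $(V_t)_{0\le t<T_*}$ such that each $V_t$ has law $dm$ and
\begin{equation}\label{BM}
\E[f(V_s)\,|\,V_u,\ u\ge t]=(P_{s,t}f)(V_t),\qquad s\le t.
\end{equation}

The operator $P_{0,t}$ commutes with $G$. On each isotypic subspace of $C(M)$ it solves a finite-dimensional linear differential equation, so it is invertible there. The coordinates of the inclusion $\mathrm{id}:M\to\R^D$ lie in a finite sum of such subspaces. We can therefore define the equivariant map $Z_t=P_{0,t}^{-1}\mathrm{id}$, which is the field renormalization, and the renormalized block spin
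\[
V_t^\beta=\frac1{|\Box_t|}\sum_{x\in\Box_t}Z_t(U(x)),\qquad\Box_t=[0,e^{\beta t})^2\cap\Z^2.
\]
Note that $V_0^\beta=U(0)$. Below, functions on $M$ are extended continuously to $\R^D$ in an arbitrary way.

\begin{mainresult}\label{main}
The following holds as $\beta\to\infty$, for all $f,f'\in C(M)$ and $0\le s\le t<T_*$.
\begin{enumerate}
\item[(a)] The finite-dimensional distributions of $(V_t^\beta)_{0\le t<T_*}$ converge to those of the Brownian motion of the Ricci flow.
\item[(b)] $|\Box_t|^{-1}\sum_{x\in\Box_t}f(V_s^\beta(x))-(P_{s,t}f)(V_t^\beta)\to0$ in probability.
\item[(c)] If $\beta^{-1}\log|x_\beta|\to t$, then
\[
\la f(U(0))\,f'(U(x_\beta))\ra\to\int_M(P_{0,t}f)(P_{0,t}f')\,dm.
\]
\end{enumerate}
\end{mainresult}

Define the correlation length by $\xi_\beta^{-1}=-\lim_kk^{-1}\log\big(\la U(0)\cdot U(ke_2)\ra-|\la U(0)\ra|^2\big)$. The limit exists by \eqref{spectral} below.

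\begin{maincor}\label{cor}
We have $\liminf_{\beta\to\infty}\beta^{-1}\log\xi_\beta\ge T_*$. If $\Ric(g_0)=rg_0$ with $r>0$, then $T_*=2\pi/r$. In this case, if $-\Delta_{g_0}f=\lambda f$ with $\lambda>0$ and $\beta^{-1}\log|x_\beta|\to t\in[0,\infty)$, then
\[
\la f(U(0))\,f(U(x_\beta))\ra\to\Big(1-\frac{rt}{2\pi}\Big)_+^{\lambda/r}\int_Mf^2\,dm.
\]
\end{maincor}

Both statements are proved in Subsection \ref{final}.

\begin{remark}
Let us add some examples and comments.
\begin{enumerate}
\item For the unit sphere in $\R^N$, $N\ge3$, we have $r=N-2$ and $\lambda=N-1$. We obtain the leading-logarithm formula of \cite{Po75,BZ76},
\[
\la U(0)\cdot U(x_\beta)\ra\to\Big(1-\frac{N-2}{2\pi}\,t\Big)_+^{\frac{N-1}{N-2}},
\]
and $\xi_\beta\ge e^{(2\pi/(N-2)-o(1))\beta}$. The linear infrared bound gives the rate $2\pi/N$.
\item For $M=SU(N)\subset\mathbb C^{N\times N}$ the action is $\sum\mathrm{Re}\tr(1-U(x)U(x+e_\mu)^*)$, and $r=N/2$, $\lambda=N-1/N$. Hence
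\[
\tfrac1N\la\tr U(0)U(x_\beta)^*\ra\to\big(1-\tfrac N{4\pi}t\big)_+^{2-2/N^2}.
\]
For $N=2$ this is the action of \cite{DST24}. There $Z_t$ is a multiple of $\mathrm{id}$, so $V^\beta_t$ is asymptotically their average $\mathcal C(U)$ with $L=e^{\beta t}$. The running inverse coupling is $\beta-\frac1{2\pi}\log L$.
\item For $\mathbb{CP}^{N-1}$, realized by rank one projections, $r=N$ and $\lambda=2N$. The normalized truncated two-point function tends to $(1-Nt/2\pi)_+^2$.
\item No assumption is made on the sign of the curvature or on the topology of $M$. For squashed spheres, flag manifolds or left-invariant metrics on a compact group, \eqref{ricci} is a system for several coupling constants. The whole tensor $g_t$ can be read off from the limit, because $g_t^{-1}/2\pi$ is the diffusion matrix of $V$.
\end{enumerate}
\end{remark}

\section{Preparations}\label{prep}

\subsection{Consequences of reflection positivity}

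Since $|U(x)|$ is constant, the weight of a bond is proportional to $e^{\beta U(x)\cdot U(x+e_\mu)}$, which is a positive semidefinite kernel. A \emph{row polynomial} is a real polynomial $A$ in the components of finitely many $U(ye_1)$, $y\in\Z$. We write $|A|_1$ for the sum of the moduli of its coefficients and $\partial^kA$ for the tensor of its $k$-th partial derivatives. Column polynomials are defined in the same way, and everything below holds for them with the axes interchanged.

\begin{lemma}\label{gauss-dom}
For every row polynomial $A$,
\[
\la(A-A(e_2))^2\ra\le\sum_{k\ge1}\frac1{k!\,\beta^k}\la|\partial^kA|^2\ra.
\]
\end{lemma}

\begin{proof}
It suffices to work on a large torus. Let $s,s'\in M^n$ be the rows $0$ and $1$. In the Fock space over $\mathbb C^{nD}$ with $[a_i,a_{i'}^*]=\delta_{ii'}/\beta$, the coherent vectors satisfy $a_i\mathsf e_s=s_i\mathsf e_s$ and $(\mathsf e_s,\mathsf e_{s'})=e^{\beta s\cdot s'}$. Put $\mathsf A=A(a)$ and $\mathsf D=\mathsf A-\mathsf A^*$. Then $\mathsf D^*\mathsf D=2\mathsf A^*\mathsf A-\mathsf A^2-\mathsf A^{*2}+[\mathsf A,\mathsf A^*]$. Wick ordering of the commutator gives
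\[
(\mathsf D\mathsf e_s,\mathsf D\mathsf e_{s'})=e^{\beta s\cdot s'}\Big\{\sum_{k\ge1}\frac{\partial^kA(s)\cdot\partial^kA(s')}{k!\,\beta^k}-(A(s)-A(s'))^2\Big\}.
\]
So this kernel is positive semidefinite. The joint density of $s,s'$ is proportional to $e^{\beta s\cdot s'}\mathsf K(s,s')$, where $\mathsf K=\mathsf W(\mathsf k\mathsf W)^{n-1}$. Here $\mathsf k$ is the operator with kernel $e^{\beta s\cdot s'}$, and $\mathsf W>0$ multiplies by the weight of the bonds within a row. The kernel $\mathsf K$ is also positive semidefinite, and the integral of a product of two such kernels is non-negative. Hence the curly bracket has non-negative expectation. The claim follows from the Cauchy--Schwarz inequality.
\end{proof}

Reflection positivity through sites and through bonds gives a transfer operator with spectrum in $[0,1]$, which commutes with horizontal translations, see \cite{GJ} or \cite[Section 5]{AD21}. By the spectral theorem, each row polynomial has a positive measure $\varrho_A$ on $[0,1]\times[-\pi,\pi]$ with
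\begin{equation}\label{spectral}
\la A\,A(x)\ra=\int\lambda^{|x_2|}e^{iqx_1}\varrho_A(d\lambda,dq),\qquad\sigma_A(dp)=\int_\lambda\mathsf P_\lambda(dp_2)\,\varrho_A(d\lambda,dp_1).
\end{equation}
Here $\mathsf P_\lambda(dp_2)=\frac{1-\lambda^2}{|1-\lambda e^{ip_2}|^2}\frac{dp_2}{2\pi}$ for $\lambda<1$, and $\mathsf P_1=\delta_0$. We also put
\[
\partial_qA=\sum_{y\in\Z}e^{iqy}\,\frac{\partial A(ye_1)}{\partial U(0)}.
\]

\begin{lemma}\label{IR}
Let $A$ be a row polynomial and $\beta\ge1$. There is a constant $C$, depending only on $M$ and the degree of $A$, such that $\gamma_A(q):=\la|\partial_qA|^2\ra+C|A|_1^2/\beta$ satisfies
\begin{align}
\int_\lambda2(1-\lambda)\,\varrho_A(d\lambda,dq)&\le\frac{\gamma_A(q)}\beta\,\frac{dq}{2\pi},\label{sumrule}\\
\sigma_A(dp)&\le\frac{\gamma_A(p_1)}{\beta\sin^2\min(|p_2|,\pi/2)}\,\frac{dp}{4\pi^2}\qquad\text{on }p_2\ne0.\label{IR-bound}
\end{align}
\end{lemma}

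\begin{proof}
Apply Lemma \ref{gauss-dom} to the real and imaginary parts of $\sum_y\phi(y)A(ye_1)$, with $\phi$ finitely supported, and let $\hat\phi(q)=\sum\phi(y)e^{iqy}$. The left side is $\int2(1-\lambda)|\hat\phi(q)|^2d\varrho_A$. By translation invariance and Plancherel's theorem, the term $k=1$ is $\beta^{-1}\int|\hat\phi(q)|^2\la|\partial_qA|^2\ra\frac{dq}{2\pi}$.

The other terms add up to at most $C\beta^{-2}|A|_1^2\|\phi\|_{\ell^2}^2$. By the triangle inequality it suffices to see this for a monomial. Each of its translates has boundedly many non-zero derivatives, and each variable occurs in boundedly many translates.

Every non-negative trigonometric polynomial has the form $|\hat\phi|^2$, so \eqref{sumrule} follows. It implies \eqref{IR-bound}, because $|1-\lambda e^{ip_2}|\ge\sin\min(|p_2|,\pi/2)$.
\end{proof}

The Noether current is the linear form $J_\mu(X)=XU(0)\cdot U(e_\mu)$ on $\fg$. We write $J_\mu(x;X)$ for its translate.

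\begin{lemma}\label{dia}
For deterministic $a\in\ell^1(\Z^2;\fg^2)$,
\[
\Big\la\exp\sum_{x,\mu}J_\mu(x;a_\mu(x))\Big\ra\le\exp\big(C\beta^{-1}\|a\|_{\ell^2}^2\big).
\]
\end{lemma}

\begin{proof}
This follows from the diamagnetic inequality \cite{BFS79}, whose proof we recall. Let $\mathsf Z(O)$ be the partition function on the torus with bond weights $e^{\beta O_\mu(x)U(x)\cdot U(x+e_\mu)}$, where $O_\mu(x)\in G$. Take a maximizer $O$ with the fewest bonds on which $O\ne1$. If there is such a bond, reflect in a line bisecting it. The Cauchy--Schwarz inequality gives $\mathsf Z(O)^2\le\mathsf Z(O^+)\mathsf Z(O^-)$, where the reflected fields $O^\pm$ equal $1$ on all cut bonds. Both are maximizers and one has fewer non-trivial bonds, a contradiction. Thus $\mathsf Z(O)\le\mathsf Z(1)$.

Now take $O=e^{a/\beta}$ with $a$ finitely supported, and use $\beta(e^{a/\beta}-1)U\cdot U'\ge aU\cdot U'-C|a|^2/\beta$. Then let $n\to\infty$ and extend to $\ell^1$ by continuity.
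\end{proof}

\subsection{The limiting probability space}

Fix a sequence $\beta\to\infty$, $\beta\ge2$, and a free ultrafilter on it. From now on $\lim$ and $o(1)$ refer to this ultrafilter. The limits in Theorem \ref{main} will not depend on these choices, so they exist in the usual sense.

Let $\mathfrak D$ be the completion of the smooth local functions in the norm $\|A\|_*=\|A\|_\infty+\sum_y\|\Lie_yA\|_\infty$.

\begin{definition}
A family $A=(A_\beta)$ in $\mathfrak D$ is \emph{tame} if $\|A_\beta\|_*\le\beta^C$ and $\sup_\beta\la|A_\beta|^k\ra<\infty$ for all $k$. A family is \emph{negligible} if its supremum norm is $O(e^{-c\beta})$ for some $c>0$.
\end{definition}

Tame families are closed under sums, products and composition with smooth compactly supported functions. The joint laws of finitely many of them are tight, so they have limits. Kolmogorov's theorem gives a probability space $(\Omega,\F,\mathbb P)$ generated by random variables $[A]$ with these limiting laws. We say that $A$ \emph{represents} $[A]$. All moments converge, and bounded variables of the form $[A]$ are dense in $L^k(\mathbb P)$, $k<\infty$. Suppose a family of multipliers is uniformly bounded on each $L^k$, $1<k<\infty$, and $\|\check{\mathsf m}\|_{\ell^1}\le\beta^C$. Then it preserves tameness, and so it acts on $L^k(\mathbb P)$.

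Every sequence $(x_\beta)$ in $\Z^2$ defines a measure preserving shift $[A]\mapsto[A(x_\beta)]$. For $t\ge0$ let $\F_t$ consist of the events that are invariant, up to null sets, under all shifts with
\[
\lim\beta^{-1}\log(1+|x_\beta|)<t.
\]
Let $E_t=\E[\,\cdot\,|\F_t]$. Then $\F_0=\F$, the $\F_t$ decrease, and $\bigcap_{s<t}\F_s=\F_t$ for $t>0$.

The kernel of $\Phi_s$, $s>0$, is a smooth bump of width $e^{\beta s}$. Hence $\Phi_sF$ is $\F_s$-measurable, and $\Phi_sF=F$ if $F$ is $\F_t$-measurable with $t>s$. As $\Phi_s$ is self-adjoint, $\Phi_s-E_t=\Phi_s(E_s-E_t)$. By reverse martingale convergence,
\begin{equation}\label{E-limit}
E_t=\lim_{s\uparrow t}\Phi_s\qquad\text{strongly in }L^2(\mathbb P).
\end{equation}

\begin{definition}
A variable $F$ is \emph{regular} if $F=[A]=[A']$, where $A$ is a family of row polynomials and $A'$ is a family of column polynomials, with degrees and norms $|\cdot|_1$ bounded in $\beta$.
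\end{definition}

Regular variables are bounded and form an algebra, which contains the polynomials in $U(0)$.

\begin{lemma}\label{regular}
Let $F=[A]$ be regular.
\begin{enumerate}
\item[(a)] On $p\ne0$ we have $\sigma_A\le C\beta^{-1}|p|^{-2}dp$, up to a measure of mass $o(1)$.
\item[(b)] The map $t\mapsto E_tF$ is continuous in $L^2$, and $\|E_tF\|_2^2=\lim\sigma_A(|p_1|\le e^{-\beta t})$ for $t>0$.
\item[(c)] $E_tF$ is represented by the average of $A(x)$ over any square, horizontal segment or vertical segment of side $\lceil e^{\beta t}\rceil$ containing the origin. In particular, $E_tF$ is regular.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\|A-A'\|_2\to0$, the total variation of $\sigma_A-\sigma_{A'}$ tends to zero. To obtain (a), use \eqref{IR-bound} for $A$ where $|p_2|\ge|p_1|$, and for $A'$ elsewhere. From (a) and \eqref{E-limit} we get $\|E_sF-E_tF\|_2^2\le C|t-s|$ for $s,t\ge0$.

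Part (c) is trivial for $t=0$, so let $0<s<t<s'$. Let $\mathsf w$ be the multiplier of one of the averages in (c), or the indicator of $|p_1|\le e^{-\beta t}$. Then $|\mathsf w|\le1$, and $\mathsf w\to1$ uniformly on $|p|\le e^{-\beta s'}$. On $|p|\ge e^{-\beta s}$ it is exponentially small outside sectors of exponentially small angle. By (a), $\lim\|(\mathsf w-\Phi_s)A\|_2^2\le C(s'-s)$. Now let $s,s'\to t$.
\end{proof}

The closure of the regular variables in $L^\infty(\mathbb P)$ is stable under continuous functions and under all $E_t$. By approximation, the continuity in (b) and the representation by averages in (c) extend to this closure.

\subsection{Momentum bands and slow families}\label{bands}

Fix $0<T<T_*$ and a large integer $K$. Put
\[
h=T/K,\qquad t_j=jh,\qquad\eta=h^2,\qquad\tau=\frac h{2\pi},\qquad\tilde\tau=\frac{h-4\eta}{2\pi}.
\]
Let $\psi^{(l)}(p)=\varphi(2^lp)-\varphi(2^{l+1}p)$ and
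\[
I_j=\{l\in\mathbb N:\ e^{\beta(t_j+2\eta)}\le2^l\le e^{\beta(t_{j+1}-2\eta)}\},\qquad\psi_j=\sum_{l\in I_j}\psi^{(l)}.
\]
Then $0\le\psi_j\le1$, and for every smooth function $\kappa$ on the circle
\begin{equation}\label{log}
\lim\frac1\beta\int\frac{\kappa(\theta)\psi_j(p)^k}{|p|^2}\frac{dp}{4\pi^2}=\tilde\tau\bar\kappa,\qquad k=1,2.
\end{equation}
By integration by parts, the kernel of $|p|^{-d}\kappa(\theta)\psi^{(l)}$ is bounded by
\begin{equation}\label{kernel}
C\,2^{(d-2)l}(1+2^{-l}|x|)^{-10},
\end{equation}
and each lattice difference gains a factor $2^{-l}$. So $\kappa(\theta)\psi_j$ is a Calder\'on--Zygmund multiplier. Its norm on $\ell^k(\Z^2)$, $1<k<\infty$, is bounded independently of $\beta,h,j$ \cite{St70}. Bounds on $\ell^k(\Z^2)$ for operators built from finitely many summable kernels carry over to stationary fields, by restricting the field to a large box. This is the transference principle \cite{CW77}.

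\begin{definition}
A tame family $A$ is \emph{slow at scale $s$} if it has spectrum in $|p|\le C_he^{-\beta s}$ and $\sup_y\|\Lie_yA\|_\infty\le\beta^Ce^{-2\beta s}$. It is \emph{$j$-slow} if it is slow at scale $t_{j+1}-\eta$.
\end{definition}

The families that are slow at scale $s$ form an algebra, which contains $\Phi_sA$ for all tame $A$. They represent $\F_s$-measurable variables and satisfy
\begin{equation}\label{slow}
\|A(x)-A\|_\infty\le\beta^C|x|e^{-\beta s},\qquad\sum_y\|\Lie_yA\|_\infty^2\le\beta^Ce^{-2\beta s}.
\end{equation}
By applying $\Phi_{t_{j+1}-\eta}$ we see that every $\F_{t_{j+1}}$-measurable $[A]$ has a $j$-slow representative. In the same way, every bounded $\F_{t_{j+1}}$-measurable variable is a limit, in all $L^k$ with $k<\infty$, of variables with $j$-slow representatives.

\begin{lemma}\label{cond}
Let $\mathsf m=\kappa(\theta)\psi_j$ with $\kappa$ smooth, real and even, and let $E'=E_{t_{j+1}}$. Then $\mathsf mE'=E'\mathsf m=0$, and for $F,F'\in L^4(\mathbb P)$
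\[
E'[F'\,\mathsf mF]=E'[F\,\mathsf mF'],\qquad E'|\mathsf mF|^2\le\sup|\kappa|^2\,E'F^2,\qquad E'|\mathsf mF|^4\le CE'F^4.
\]
\end{lemma}

\begin{proof}
By \eqref{kernel} and \eqref{slow}, $\mathsf m(\chi A)-\chi\mathsf mA$ is negligible when $\chi$ is $j$-slow and $A$ is tame. Hence $\mathsf m$ commutes with multiplication by bounded $\F_{t_{j+1}}$-measurable variables. It is self-adjoint and $\mathsf m1=0$. The conditional statements follow from the unconditional ones by inserting indicator functions.
\end{proof}

\section{Geometric considerations}\label{geom}

\subsection{The averaging map}

The invariant metrics on $M$ form an open convex cone in a finite-dimensional space. The compact curve $(g_t)_{t\le T}$ lies in the interior of the convex hull of finitely many invariant metrics $g^{(i)}$. Thus $g_t=\sum_ic_i(t)g^{(i)}$ with $c\le c_i(t)\le1$ for some $c>0$. Take the direct sum of Moore's embeddings for the $g^{(i)}$, and weight the scalar products by $c_i(t)$. We obtain one equivariant embedding $\iota:M\to\cV$, and invariant scalar products $(\cdot,\cdot)_t$ on $\cV$ which range over a compact set and induce $g_t$. When dealing with block spins we identify $M$ with $\iota(M)$.

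For given $t$ we use $(\cdot,\cdot)_t$, written as a dot, to identify $\cV$ with its dual. The inverse metric $g_t^{-1}(m)\in\cV\otimes\cV$ then becomes the orthogonal projection $\Pi_m$ onto $T_mM$. Let $\pi_t:\cV\to\cV$ be smooth, equivariant and compactly supported, and equal to the nearest point projection on a neighbourhood of $M$ that does not depend on $t$.

\begin{lemma}\label{gauss}
Let $B$ be an $M$-valued random variable with mean $\bar B$ and $\E|B-\bar B|^4\le Ch^2$. Put $B'=\pi_t(\bar B)$. For small $h$,
\[
B'\in M,\qquad\E|B-B'|^4=O(h^2),\qquad\bar B-B'=O(h).
\]
If moreover $\Cov B=\tau\Pi_{B'}+O(h\delta)$ with $\delta\ge\sqrt h$, then
\begin{align}
\E f(B)&=f(B')+\frac h{4\pi}\Delta_{g_t}f(B')+O(h\delta\|f\|_{C^3}),\label{heat}\\
d\pi_t(\bar B)\,\E[g_t^{-1}(B)]\,d\pi_t(\bar B)^*&\le(1+Ch\delta)\,g_{t+h}^{-1}(B').\label{gauss-eq}
\end{align}
\end{lemma}

\begin{proof}
We have $\mathrm{dist}(\bar B,M)\le\E|B-\bar B|=O(\sqrt h)$, which gives the first two claims. Let $\Pi=\Pi_{B'}$ and $w=\Pi(B-B')$, and let $\II$ be the second fundamental form at $B'$. Since $\bar B-B'$ is normal, $\E w=0$ and $\E\,w\otimes w=\Pi(\Cov B)\Pi$. Write $M$ near $B'$ as a graph over its tangent space. For unit $u\in T_{B'}M$ we find, up to errors $O(|B-B'|^3)$,
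\[
B-B'\simeq w+\tfrac12\II(w,w),\quad f(B)\simeq f+df(w)+\tfrac12\nabla^2f(w,w),\quad|\Pi_Bu|^2\simeq1-|\II(w,u)|^2.
\]
By compactness these estimates hold for all $B\in M$. The first gives $\bar B-B'=\frac12\E\,\II(w,w)+O(h^{3/2})$, and the second gives \eqref{heat}.

Next, $d\pi_t(\bar B)=(1-\mathsf h)^{-1}\Pi$, where $\mathsf h$ is the symmetric operator on $T_{B'}M$ with $u\cdot\mathsf hu=\II(u,u)\cdot(\bar B-B')$. The left side of \eqref{gauss-eq} is therefore supported on $T_{B'}M$, and its value on $u$ is
\[
1+\E\big[\II(w,w)\cdot\II(u,u)-|\II(w,u)|^2\big]+O(h^{3/2})=1+\tau\Ric(u,u)+O(h\delta),
\]
by the Gauss equation. By \eqref{ricci}, the value of $g_{t+h}^{-1}(B')$ on $u$ is $1+\tau\Ric(u,u)+O(h^2)$.
\end{proof}

\subsection{An identity for Killing fields}

Each $X\in\fg$ defines the Killing field $m\mapsto Xm$. The number
\[
\rho(t)=\sum_bg_t(X_bm,X_bm)
\]
does not depend on $m$. We sum Bochner's formula $\frac12\Delta|X|^2=|\nabla X|^2-\Ric(X,X)$ over the basis and use \eqref{ricci}. This gives
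\begin{equation}\label{bochner}
2\pi\dot\rho(t)=-\sum_b\Ric(X_b,X_b)=-\sum_b|\nabla X_b|^2.
\end{equation}
The next lemma provides the coefficients of our correctors. It will be essential that they are antisymmetric.

\begin{lemma}\label{Lambda}
There are linear maps $\Lambda=\Lambda_{t,m}$ from $\cV$ to the antisymmetric operators on $\fg$, smooth in $m\in M$ and uniformly bounded for $t\le T$, with the following properties. We have $\Lambda=\Lambda\circ\Pi_m$, and the operators $\ell_X(u)=(\Lambda(u)X)m$ and $\ell_b=\ell_{X_b}$ on $\cV$ satisfy
\begin{equation}\label{Lambda-eq}
\sum_b\Big\{\tfrac12\tr(\ell_b^*\ell_b)-\tfrac12\tr(\ell_b^2)-\tr\big(u\mapsto[X_b,\Lambda(u)X_b]m\big)\Big\}=2\pi\dot\rho(t).
\end{equation}
\end{lemma}

\begin{proof}
Define $u^\flat\in\fg$ by $u^\flat\cdot X=u\cdot Xm$. The map $u\mapsto u^\flat$ vanishes on normal vectors. It maps $T_mM$ bijectively onto the orthogonal complement of the isotropy algebra. Define a trilinear form by $\mathsf b(X;u^\flat,w^\flat)=(\nabla_uX)\cdot w$ for tangent $u,w$, and let it vanish if one of the last two arguments is in the isotropy algebra. By the Killing equation it is antisymmetric in these two arguments. Put
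\[
(\Lambda(u)X)\cdot Y=\mathsf b(Y;u^\flat,X)-\mathsf b(X;u^\flat,Y)-\mathsf b(u^\flat;X,Y).
\]
This is antisymmetric in $X,Y$. Moreover $\ell_X(u)\cdot w-\ell_X(w)\cdot u=-2\mathsf b(X;u^\flat,w^\flat)$. So the antisymmetric part of $\ell_X$ is $-\nabla X$, and the first two terms in \eqref{Lambda-eq} add up to $|\nabla X_b|^2$.

For the third term we use $[X,Y]m=\nabla_{Ym}X-\nabla_{Xm}Y$. The antisymmetry of $\Lambda(u)$ gives $\sum_b\nabla_{X_bm}(\Lambda(u)X_b)=-\sum_b\nabla_{\ell_b(u)}X_b$. Hence
\[
\sum_b\tr\big(u\mapsto[X_b,\Lambda(u)X_b]m\big)=2\sum_b\tr\big((\nabla X_b)\ell_b\big)=2\sum_b|\nabla X_b|^2.
\]
Now \eqref{Lambda-eq} follows from \eqref{bochner}.
\end{proof}

We extend $\Lambda_{t,m}$ to a smooth compactly supported function of $m\in\cV$.

\subsection{Variational calculus on the configuration space}

Fix a momentum $q\in[-\pi,\pi]^2$. To $\xi\in\mathfrak D\otimes\fg_{\mathbb C}$ we associate the field of infinitesimal rotations $\xi_x=e^{iqx}\xi(x)$, and we put $\nabla_\mu\xi=\xi_{e_\mu}-\xi_0$. Let $K_\mu(X,Y)$ be the symmetric part of $XU(0)\cdot YU(e_\mu)$. Define the sesquilinear form $\cB=\cB_K+\cB_J+\cB_I+\cB_C$ by
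\begin{align*}
\cB_K(\xi,\zeta)&=\sum_\mu\la K_\mu(\overline{\nabla_\mu\xi},\nabla_\mu\zeta)\ra,&
\cB_J(\xi,\zeta)&=\sum_\mu\la J_\mu([\overline{\nabla_\mu\xi},\zeta+\tfrac12\nabla_\mu\zeta])\ra,\\
\cB_I(\xi,\zeta)&=\frac1\beta\sum_{y,a,b}\la\Lie_y^a\zeta_0^b\;\overline{\Lie_0^b\xi_y^a}\ra,&
\cB_C(\xi,\zeta)&=\frac1\beta\sum_{a,b}\la\zeta^b\,[\Lie_0^a,\Lie_0^b]\overline{\xi^a}\ra.
\end{align*}
The commutator in $\cB_C$ is a first order operator. The following is Mermin's inequality \cite{Me67} for rotations that depend on the configuration.

\begin{lemma}\label{mermin}
The form $\cB$ is non-negative, and $\cB_K$, $\cB_I$ and $\cB_J+\cB_C$ are Hermitian. Let $F\in\mathfrak D$ be real, and let $\hat G_F(q)\frac{dq}{4\pi^2}$ be the absolutely continuous part of $\sigma_F$. For almost every $q$ and all $\xi$,
\begin{equation}\label{mermin-eq}
\Big|\sum_y\la\xi_y\cdot\Lie_yF\ra\Big|^2\le\beta\,\cB(\xi,\xi)\,\hat G_F(q).
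\end{equation}
\end{lemma}

\begin{proof}
First let $(\xi_x)$ and $(\zeta_x)$ be finitely supported fields of smooth local functions. Write $i=(x,a)$, sum over repeated indices, and put $\Div\xi=\beta\xi_i\Lie_i\mathcal A-\Lie_i\xi_i$. The invariance of $dm$ gives the Ward identity
\begin{equation}\label{ward}
\la F\Div\xi\ra=\la\xi_i\Lie_iF\ra.
\end{equation}
Using it twice, as in the usual computation of the variance of a divergence, we get
\[
\la\Div\xi\,\Div\zeta\ra=\big\la\beta\,\zeta_k\xi_i\,\Lie_k\Lie_i\mathcal A+(\Lie_i\zeta_k)(\Lie_k\xi_i)+\zeta_k[\Lie_i,\Lie_k]\xi_i\big\ra.
\]
We have $\xi_i\Lie_i\mathcal A=\sum_{x,\mu}J_\mu(x;\xi_{x+e_\mu}-\xi_x)$. For fixed $X$,
\[
\zeta_k\Lie_kJ_\mu(X)=X\zeta_0U(0)\cdot U(e_\mu)+XU(0)\cdot\zeta_{e_\mu}U(e_\mu)=K_\mu(X,\nabla_\mu\zeta)+J_\mu([X,\zeta_0+\tfrac12\nabla_\mu\zeta]).
\]
The resulting identity contains only first derivatives of $\xi$ and $\zeta$, so it extends to $\mathfrak D$.

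Now let $\phi_L(x)=L^{-1}\phi(x/L)$, with $\phi\in C_c^\infty(\R^2)$ real and $\int\phi^2=1$. At fixed $\beta$ we obtain $\la\overline{\Div(\phi_L\xi)}\Div(\phi_L\zeta)\ra\to\beta\cB(\xi,\zeta)$ as $L\to\infty$. So $\cB$ is Hermitian and non-negative. The form $\cB_K$ is clearly Hermitian, and so is $\cB_I$ by translation invariance.

Finally, apply \eqref{ward} and the Cauchy--Schwarz inequality to $\phi_L\xi$ and $F_L=\sum_x\phi_L(x)e^{-iqx}F(x)$. The quantity $\la|F_L|^2\ra$ is the convolution of $\sigma_F$ with an approximate identity, and it tends to $\hat G_F(q)$ for almost every $q$. This gives \eqref{mermin-eq}.
\end{proof}

\section{Analytic considerations}\label{anal}

In Subsection \ref{iteration} we state the upper and the lower bound on the fluctuations and deduce the Ricci flow from them. The two bounds are proved in Subsections \ref{upper} and \ref{lower}.

\subsection{The renormalization group iteration}\label{iteration}

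On the limiting space we define the block spins $B_j$ and the tensors $\Gamma_j\in\cV\otimes\cV$ by
\begin{align*}
B_0&=\iota(U(0)),&B_{j+1}&=\pi_{t_j}(\bar B_j),\qquad\bar B_j=E_{t_{j+1}}B_j,\\
\Gamma_0&=g_0^{-1}(B_0),&\Gamma_{j+1}&=d\pi_{t_j}(\bar B_j)\,E_{t_{j+1}}[\Gamma_j]\,d\pi_{t_j}(\bar B_j)^*.
\end{align*}
They are $\F_{t_j}$-measurable, and they are uniform limits of regular variables. All statements about random variables below hold almost surely.

\begin{proposition}\label{P-upper}
For $j<K$ and smooth $f:\cV\to\R$,
\[
\Var\big(f(B_j)\,|\,\F_{t_{j+1}}\big)\le\tau\,E_{t_{j+1}}\big[\Gamma_j(df(B_j),df(B_j))\big].
\]
\end{proposition}

To state the lower bound, put $\Lambda_j=\Lambda_{t_j,B_{j+1}}$. For smooth even $\kappa$ and $a\in\fg^2$ let
\[
\Sigma_j(\kappa)=E_{t_{j+1}}\big[\psi_jB_j\otimes\kappa(\theta)\psi_jB_j\big],\qquad(R_ja)_\mu=\sum_\nu\Lambda_j(\theta_\mu\theta_\nu\psi_jB_j)\,a_\nu.
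\]
By Lemma \ref{cond} the matrix $\Sigma_j(\kappa)$ is symmetric. The operator $R_j$ on $\fg^2$ is antisymmetric.

\begin{proposition}\label{P-lower}
Let $k<K$ and suppose that, for all $j\le k$,
\begin{equation}\label{moment}
B_j,B_{j+1}\in M,\qquad E_{t_{j+1}}|B_j-B_{j+1}|^4\le Ch^2.
\end{equation}
Then there are $\F_{t_{j+1}}$-measurable quadratic forms $H_j$ on $\fg^2$, $j\le k$, which do not depend on $k$ and have the following properties. With $\ell_b$ taken at $(t_j,B_{j+1})$,
\begin{equation}\label{H}
|H_j|\le Ch,\qquad\Tr H_j=h\dot\rho(t_j)-\frac\tau2\sum_b\tr(\ell_b^*\ell_b)+O(h^{3/2}).
\end{equation}
Define
\begin{equation}\label{Q}
Q_0(a)=\sum_\mu g_0(a_\mu B_0,a_\mu B_0),\qquad Q_{j+1}(a)=E_{t_{j+1}}[Q_j(a+R_ja)]+H_j(a).
\end{equation}
Then for each smooth even $\kappa\ge0$, and all $X\in\fg$ and $u\in\cV$,
\begin{equation}\label{CR}
\int\kappa(\theta)\,E_{t_{k+1}}Q_k(\theta\otimes X)\,d\theta-2\bar\kappa\,u\cdot X\bar B_k+\tilde\tau^{-1}u\cdot\Sigma_k(\kappa)u\ge0.
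\end{equation}
\end{proposition}

The form $Q_k$ bounds the cost of a slow rotation with gradient $a$, after correction at all scales below $e^{\beta t_k}$. We now combine the two propositions.

\begin{theorem}\label{flow}
For $h$ small enough and all $j<K$, \eqref{moment} holds and
\begin{equation}\label{cov}
\Cov(B_j\,|\,\F_{t_{j+1}})=\frac h{2\pi}\,g_{t_j}^{-1}(B_{j+1})+O(h^{3/2}).
\end{equation}
\end{theorem}

\begin{proof}
Put $\delta_j=C_1\sqrt h\,(1+C_2h)^j$. We show by induction that
\begin{equation}\label{induction}
B_j\in M,\qquad\Gamma_j\le(1+\delta_j)\,g_{t_j}^{-1}(B_j),\qquad\Tr Q_j+\sqrt h\,|Q_j|^2\le\rho(t_j)+\delta_j.
\end{equation}
For $j=0$ this holds if $C_1\ge1$ is large. We will take $h$ so small that $\delta_K\le1$. The constants in the following steps use only $\sqrt h\le\delta_j\le1$, so they do not depend on $C_1$ or $C_2$.

Assume \eqref{induction} up to $j$. We drop the index $j$ and mark $j+1$ by a prime. We use the scalar product at time $t_j$, and write $\Pi=\Pi_{B'}$ and $\bar Q=E'Q$.

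\smallskip\noindent\emph{Step 1: a priori bounds.} Proposition \ref{P-upper} with linear $f$ gives $\Cov'B\le\tau(1+\delta)E'\Pi_B$. Next take $f=|\cdot-c|^2$. Both sides are polynomials in $c$, so we may put $c=\bar B$. This gives
\[
E'|B-\bar B|^4\le(E'|B-\bar B|^2)^2+8\tau E'|B-\bar B|^2\le Ch^2.
\]
Lemma \ref{gauss}, applied to the conditional law of $B$, gives \eqref{moment} and $\bar B-B'=O(h)$. So Proposition \ref{P-lower} applies with $k=j$. Also $E'\Pi_B=\Pi+O(\sqrt h)$. By Lemma \ref{cond},
\begin{equation}\label{apriori}
\Sigma(1)\le\Cov'B\le\tau\Pi+Ch\delta,\qquad E'R=0,\qquad E'|R|^4\le Ch^2.
\end{equation}
We have $|a+Ra|^2=|a|^2+|Ra|^2$. Hence the essential suprema of the operator norms satisfy $\|Q'\|\le(1+Ch)\|Q\|+Ch$. The same held at the earlier steps, so $|Q|\le C$.

\smallskip\noindent\emph{Step 2: the two bounds meet.} Define the deviations
\[
\alpha_\kappa(X)=\int\kappa(\theta)\bar Q(\theta\otimes X)\,d\theta-\bar\kappa|XB'|^2,\qquad\omega_\kappa(u)=\tilde\tau^{-1}u\cdot\Sigma(\kappa)u-\bar\kappa|\Pi u|^2.
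\]
For $0\le\kappa\le1$, inequality \eqref{CR} and $\bar B-B'=O(h)$ give
\[
\mathcal N_\kappa(X,u):=\bar\kappa|XB'-\Pi u|^2+\alpha_\kappa(X)+\omega_\kappa(u)+Ch(|X|^2+|u|^2)\ge0.
\]
Let $\mathcal S=\{(X,u):XB'=\Pi u\}$. Every $X$, and every $u$, can be completed to an element of $\mathcal S$ of comparable norm.

By \eqref{apriori}, $\omega_1\le C\delta$ as a quadratic form. The positivity of $\mathcal N_1$ on $\mathcal S$ then gives $\alpha_1\ge-C\delta$. On the other hand $\tr\alpha_1=\Tr\bar Q-\rho(t_j)\le\delta$ by \eqref{induction}. Hence $|\alpha_1|\le C\delta$. Using the positivity on $\mathcal S$ once more, we get $\omega_1\ge-C\delta$. Together with \eqref{apriori} this yields
\begin{equation}\label{meet}
|\alpha_1|+|\omega_1|\le C\delta,\qquad\Cov'B=\tau\Pi+O(h\delta).
\end{equation}
Now \eqref{gauss-eq} gives $\Gamma'\le(1+\delta)(1+Ch\delta)g_{t_{j+1}}^{-1}(B')$. For large $C_2$ this is the required bound on $\Gamma'$.

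\smallskip\noindent\emph{Step 3: approximate isotropy.} Let $\kappa=(\theta\cdot e)^2$ with a unit vector $e$. The form $\mathcal N_\kappa$ is bounded by $C$. On $\mathcal S$ we have $\mathcal N_\kappa\le\mathcal N_\kappa+\mathcal N_{1-\kappa}\le C\delta$ by \eqref{meet}. By the Cauchy--Schwarz inequality, the associated bilinear form is $O(\sqrt\delta)$ when one argument lies in $\mathcal S$. Choosing the other argument to be $(Y,0)$ or $(0,w)$, we get $|\alpha_\kappa|+|\omega_\kappa|\le C\sqrt\delta$.

The functions $\mathsf c=\theta_1^2-\theta_2^2$ and $\mathsf s=2\theta_1\theta_2$ are differences of two such $\kappa$. Therefore
\begin{equation}\label{iso}
|\alpha_{\mathsf c}|+|\alpha_{\mathsf s}|+|\omega_{\mathsf c}|+|\omega_{\mathsf s}|\le C\sqrt\delta.
\end{equation}

\smallskip\noindent\emph{Step 4: the trace of $Q'$.} Put $d^2=E'|Q-\bar Q|^2$. The term linear in $R$ in \eqref{Q} has zero trace, because $Q$ is symmetric and $R$ is antisymmetric. In the quadratic term we replace $Q$ by $\bar Q$, with error $O(hd)$ by \eqref{apriori}. Write $\bar Q(a)=\sum a_\mu\cdot\bar Q_{\mu\nu}a_\nu$ and $L_bu=\Lambda(u)X_b$. By Lemma \ref{cond} and $|\theta|=1$,
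\[
\Tr E'\bar Q(R\,\cdot)=\frac12\sum_{b,\mu,\nu}\tr\big(\bar Q_{\mu\nu}L_b\Sigma(\theta_\mu\theta_\nu)L_b^*\big).
\]
We expand in the basis $1,\mathsf c,\mathsf s$ of quadratic forms in $\theta$:
\begin{gather*}
\bar Q(\theta\otimes X)=|XB'|^2+\alpha_1(X)+2\mathsf c\,\alpha_{\mathsf c}(X)+2\mathsf s\,\alpha_{\mathsf s}(X),\\
\Sigma(1)=\tilde\tau(\Pi+\omega_1),\qquad\Sigma(\mathsf c)=\tilde\tau\omega_{\mathsf c},\qquad\Sigma(\mathsf s)=\tilde\tau\omega_{\mathsf s}.
\end{gather*}
The quantities in \eqref{iso} enter only through products of two of them. Thus
\[
\Tr E'\bar Q(R\,\cdot)=\frac\tau2\sum_b\tr(\ell_b^*\ell_b)+O(h\delta).
\]
Adding \eqref{H} we find $\Tr Q'=E'\Tr Q+h\dot\rho(t_j)+O(h\delta+hd)$.

Since $E'R=0$, we also have $|Q'-\bar Q|\le C(\sqrt h\,d+h)$. Hence $|Q'|^2\le E'|Q|^2-d^2+C(\sqrt h\,d+h)$. Altogether,
\[
\Tr Q'+\sqrt h\,|Q'|^2\le\rho(t_{j+1})+\delta+Ch\delta+(Chd-\sqrt h\,d^2).
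\]
The last bracket is at most $Ch^{3/2}\le Ch\delta$. For large $C_2$ this closes the induction. Finally $\delta_j\le C_1e^{C_2T}\sqrt h$, so \eqref{cov} follows from \eqref{meet}.
\end{proof}

\subsection{Upper bound on the fluctuations}\label{upper}

Each of the two versions of \eqref{IR-bound} is sharp only near one axis. The spectral representation lets us recover the sharp constant for a whole band.

\begin{lemma}\label{sharp}
Let $F=[A]=[A']$ be regular and $0\le s<t$. Suppose that $\lim\gamma_A(q_\beta)\le\gamma$ and $\lim\gamma_{A'}(q_\beta)\le\gamma$ whenever $s<\lim\beta^{-1}\log|q_\beta|^{-1}<t$. Then
\[
\|E_sF-E_tF\|_2^2\le\gamma\,\frac{t-s}{2\pi}.
\]
\end{lemma}

\begin{proof}
By Lemma \ref{regular}(b) we may shrink $[s,t]$ slightly. Then $s>0$, and the hypothesis holds uniformly on a neighbourhood of $[s,t]$. Let $I=\{e^{-\beta t}<|q|\le e^{-\beta s}\}$. By the same lemma, the left side equals $\lim\varrho_A([0,1]\times I)$.

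Let $\epsilon>0$ be small and put $c=(1-\lambda)/|q|$. We have
\[
\mathsf P_\lambda(|p_2|\le\epsilon|q|)=\frac2\pi\arctan\Big(\frac{1+\lambda}{1-\lambda}\tan\frac{\epsilon|q|}2\Big)\ge\frac2\pi\arctan\frac{(1+\lambda)\epsilon}{2c}.
\]
It follows that, for $|q|\le\epsilon$ and all $\lambda\in[0,1]$,
\begin{equation}\label{amgm}
1-r(\epsilon)\le\frac c2+\frac\pi{4\epsilon}\,\mathsf P_\lambda(|p_2|\le\epsilon|q|),
\end{equation}
where $r(\epsilon)\to0$ as $\epsilon\to0$. Indeed, this is clear for $c\ge2$. For $c\le2$ we have $\lambda\ge1-2\epsilon$. If $c\le\frac14$, the last term exceeds $1$. If $\frac14\le c\le2$, the right side tends uniformly to $\frac12(c+c^{-1})\ge1$.

Integrate \eqref{amgm} against $\varrho_A$ over $[0,1]\times I$. By \eqref{sumrule}, the first term contributes at most $\gamma(t-s)/4\pi+o(1)$. The second contributes $\frac\pi{4\epsilon}\sigma_A(p_1\in I,\ |p_2|\le\epsilon|p_1|)$. Here we replace $A$ by $A'$ and use the column version of \eqref{IR-bound}. The region $|p_2|\le|p_1|/\beta$ gives $o(1)$, since $\gamma_{A'}$ is bounded. In the remaining region $\gamma_{A'}(p_2)\le\gamma+o(1)$. So the second contribution is at most
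\[
\frac\pi{4\epsilon}\cdot\frac\gamma\beta\int_I\frac{2\epsilon}{|p_1|}\frac{dp_1}{4\pi^2}+o(1)=\gamma\,\frac{t-s}{4\pi}+o(1).
\]
Now let $\epsilon\to0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P-upper}]
Let $f_0,\dots,f_j$ be polynomial maps, with $f_j$ real valued. Put
\[
F_0=f_0(U(0)),\qquad F_i=f_i(E_{t_i}F_{i-1}),\qquad G_i=df_i(E_{t_i}F_{i-1})\cdots df_0(U(0)).
\]
We claim that
\begin{equation}\label{poly}
\Var(F_j\,|\,\F_{t_{j+1}})\le\tau\,E_{t_{j+1}}|G_j|^2.
\end{equation}
Let $\mathsf w_i$ be the average over a horizontal segment of length $\lceil e^{\beta t_i}\rceil$ starting at the origin. By Lemma \ref{regular}, $F_i$ is represented by the row polynomials $A_0=f_0(U(0))$ and $A_i=f_i(\mathsf w_iA_{i-1})$. Write $\partial_0=\partial/\partial U(0)$, and $y$ for $ye_1$.

First we check a chain rule. If $Y$ is a family of row polynomials representing a regular $\F_{t_i}$-measurable covector, then
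\begin{equation}\label{chain}
\Big[\sum_yY(y)\,\partial_0A_i(y)\Big]=[Y]\,G_i.
\end{equation}
For $i=0$ this is obvious. For $i\ge1$ the sum equals $\sum_z\tilde Y(z)\partial_0A_{i-1}(z)$, where $\tilde Y=\mathsf w_i^*\big(Y\,df_i(\mathsf w_iA_{i-1})\big)$. The expression in brackets represents a regular $\F_{t_i}$-measurable variable. By Lemma \ref{regular}(c), $\tilde Y$ represents the same variable. So \eqref{chain} follows by induction.

Now let $\chi$ be regular and $\F_{t_{j+1}}$-measurable. It has a row representative of the form $Y=\mathsf w_{j+1}Y_0$. Let $t_j<\lim\beta^{-1}\log|q|^{-1}<t_{j+1}$. Then
\[
\partial_q(YA_j)=\sum_ye^{iqy}Y(y)\,\partial_0A_j(y)+\sum_z\partial_0Y_0(z)\sum_y\check{\mathsf w}_{j+1}(y-z)e^{iqy}A_j(y).
\]
In the first sum $|y|\le C_he^{\beta t_j}$, so the phase can be dropped. By \eqref{chain} this sum represents $\chi G_j$.

In the second sum $\sum_z\|\partial_0Y_0(z)\|_\infty$ is bounded. The inner sum is given by a bounded multiplier acting on $A_j$. Since $|q|e^{\beta t_{j+1}}\to\infty$, this multiplier tends to zero uniformly outside the strips $|q|/2\le|p_1|\le2|q|$. The strips have $\sigma_{A_j}$-measure $o(1)$ by Lemma \ref{regular}(a). So the second sum tends to zero in $L^2$.

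Thus $\lim\gamma_{YA_j}(q)=\E[\chi^2|G_j|^2]$, and the same holds for columns. Lemma \ref{sharp} applied to $\chi F_j$ gives
\[
\E\big[\chi^2\big(\tau E_{t_{j+1}}|G_j|^2-\Var(F_j|\F_{t_{j+1}})\big)\big]\ge0.
\]
The variable in round brackets is regular and $\F_{t_{j+1}}$-measurable. Taking for $\chi$ arbitrary polynomials in it, we see that it is non-negative. This proves \eqref{poly}.

By $C^1$-approximation on compact sets, \eqref{poly} holds for all smooth $f_i$. Take for $f_0$ an extension of $\iota$ whose differential vanishes on the normal spaces of $M\subset\R^D$. Take $f_i=\pi_{t_{i-1}}$ for $i\ge1$, and compose the last map with $f$. Then $F_j=f(B_j)$, and $E_{t_j}|G_j|^2=\Gamma_j(df,df)$ by the tower property.
\end{proof}

\subsection{Lower bound on the fluctuations}\label{lower}

In this subsection we prove Proposition \ref{P-lower}. We use the same letters for limiting variables and for their representatives.

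\smallskip\noindent\emph{Step 1: representatives.} We represent $B_{j+1}$ by $\pi_{t_j}$ of the average of $B_j(x)$ over $\Box_{t_{j+1}}$. Then $B_j$ is bounded and equivariant, $\|B_j\|_*\le C_h$, and $B_j$ depends only on sites within distance $C_he^{\beta t_j}$ of the origin. Put $N_j^X=\sum_z\Lie_0^XB_j(z)$. Equivariance gives $XB_j=\sum_z\Lie^X_{-z}B_j$. The terms of these two sums differ by translations of length at most $C_he^{\beta t_j}$. Hence
\begin{equation}\label{N}
\Phi_{t_j+\eta}(N_j^X-XB_j)\quad\text{is negligible.}
\end{equation}
For $\Lambda_j$ we use the $j$-slow representative obtained by applying $\Phi_{t_{j+1}-\eta}$. It is bounded by $C$. Put
\[
\cK_\nu^{(l)}=-ip_\nu|p|^{-2}\psi^{(l)},\qquad\cK_{j,\nu}=\sum_{l\in I_j}\cK_\nu^{(l)},\qquad J^{(l)}=2^l\varphi(2^{l-3}p)J.
\]
Lemma \ref{dia} implies that the spectral density of $J$ is at most $C/\beta$, so $\|J^{(l)}\|_2\le C\beta^{-1/2}$. If $A$ has spectrum in $|p|\le6\cdot2^{-l}$, then
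\begin{equation}\label{Jloc}
\la J\,A\ra=\la J^{(l)}\,2^{-l}A\ra.
\end{equation}
After this replacement, negligible errors in $2^{-l}A$ can be dropped. We control the sums over $l\in I_j$ by
\[
\mathsf J_j^2=\sum_{l\in I_j}|J^{(l)}|^2,\qquad\mathsf S_j^2=\sum_{l\in I_j}|2^{-l}\cK^{(l)}B_j|^2,\qquad\mathsf M_j=\max_{l,\mu,\nu}\Big|\sum_{l'\in I_j,\,l'\ge l}\theta_\mu\theta_\nu\psi^{(l')}B_j\Big|.
\]
Lemmas \ref{A1} and \ref{A2} state that, for $j$-slow $\chi$,
\begin{equation}\label{weighted}
\lim\la|\chi|\mathsf J_j^2\ra\le Ch\,\E|\chi|,\qquad\lim\la|\chi|(\mathsf S_j^4+\mathsf M_j^4)\ra\le C\,\E\big[|\chi||B_j-B_{j+1}|^4\big].
\end{equation}
If $\chi$ is $\F_{t_{j+1}}$-measurable, the last expression is at most $Ch^2\E|\chi|$ by \eqref{moment}.

\smallskip\noindent\emph{Step 2: the forms $H_j$.} For $j$-slow $\chi$, \eqref{Jloc} gives $|\la\chi J_\mu\,\cK_{j,\nu}B_j\ra|\le C\la|\chi|\mathsf J_j\mathsf S_j\ra$. By \eqref{weighted} and H\"older's inequality, the limit of $\la\chi J_\mu\,\cK_{j,\nu}B_j\ra$ is a linear functional of $[\chi]$ which is continuous in $L^1$. Its extension to $L^1(\F_{t_{j+1}})$ has norm at most $Ch$. Hence there are $\F_{t_{j+1}}$-measurable linear maps $W_{\mu\nu}:\fg\to\cV$ with $|W_{\mu\nu}|\le Ch$ and
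\begin{equation}\label{W}
\lim\la\chi\,J_\mu(X)\,\cK_{j,\nu}B_j\ra=\E[\chi W_{\mu\nu}(X)]
\end{equation}
for all $j$-slow $\F_{t_{j+1}}$-measurable $\chi$.

The Ward identity determines the trace of $W$. Let $\mathcal G=-|p|^{-2}\psi_j$ and $A=\chi\,\mathcal GB_j$, with $\chi$ $j$-slow. By \eqref{ward} and translation invariance,
\[
\sum_\mu\la J_\mu(X)(A(e_\mu)-A)\ra=\beta^{-1}\la\Lie_0^XA\ra.
\]
On the left we split $\mathcal G$ into shells and use \eqref{Jloc}, \eqref{kernel} and \eqref{slow}. This allows us to replace $A(e_\mu)-A$ by $\chi\cK_{j,\mu}B_j$. On the right, $(\Lie_0\chi)\mathcal GB_j$ is bounded by $\beta^Ce^{-2\eta\beta}$, and $\Lie_0^X\mathcal GB_j-\check{\mathcal G}(0)N_j^X$ is negligible by \eqref{kernel}. By \eqref{log} and \eqref{N}, the right side tends to $-\tilde\tau\E[\chi XB_j]$. Therefore
\begin{equation}\label{Wtrace}
\sum_\mu W_{\mu\mu}(X)=-\tilde\tau X\bar B_j=-\tau XB_{j+1}+O(h^{3/2}|X|).
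\end{equation}
With a constant $C_3$ to be chosen, we define
\begin{equation}\label{Hdef}
H_j(a)=2\sum_{\mu,\nu}\tr\big(u\mapsto W_{\mu\nu}([a_\mu,\Lambda_j(u)a_\nu])\big)-\frac\tau2\sum_\mu\tr(\ell_{a_\mu}^2)+C_3h^{3/2}|a|^2.
\end{equation}
Only the combination \eqref{Wtrace} enters $\Tr H_j$. So \eqref{H} follows from \eqref{Lambda-eq}.

\smallskip\noindent\emph{Step 3: the trial rotation.} Fix a real $k$-slow $\chi$, an element $X\in\fg$, and momenta $q=q_\beta$ in the support of $\psi_k$. Put
\[
a^k=\chi\,\frac q{|q|}\otimes X,\qquad a^j=a^{j+1}+R_ja^{j+1}\quad(j<k).
\]
Each $a^j$ with $j\ge1$ is slow at scale $t_j$. We apply Lemma \ref{mermin} to $\xi=\sum_l\xi^{(l)}$, where $l$ runs over $I_0\cup\dots\cup I_{k-1}\cup\{\infty\}$ and
\[
\xi^{(\infty)}=\frac{\chi X}{i|q|},\qquad\xi^{(l)}=\sum_\nu\Lambda_j(\cK_\nu^{(l)}B_j)\,a_\nu^{j+1}\quad(l\in I_j).
\]
For finite $l$ the numbers $2^{-l}$ and $2^l|q|$ are exponentially small. By \eqref{kernel} and \eqref{slow} we have, up to negligible errors,
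\begin{equation}\label{grad}
\nabla_\mu\xi^{(\infty)}=a^k_\mu,\qquad\nabla_\mu\xi^{(l)}=\sum_\nu\Lambda_j(\theta_\mu\theta_\nu\psi^{(l)}B_j)\,a_\nu^{j+1}.
\end{equation}
So the band $I_j$ contributes $R_ja^{j+1}$ to the gradient, and $\nabla\xi=a^0$ up to a negligible error. We will show that
\begin{equation}\label{cost}
\lim\cB(\xi,\xi)\le\E\Big[Q_0(a^0)+\sum_{j<k}H_j(a^{j+1})\Big]=\E\,Q_k(a^k).
\end{equation}
The equality follows from \eqref{Q}, because $a^{j+1}$ is $\F_{t_{j+1}}$-measurable. By Lemma \ref{gauss-dom}, $U(e_\mu)-U(0)\to0$ in $L^2$. Hence $\lim\cB_K(\xi,\xi)=\E Q_0(a^0)$. The other three parts of $\cB$ are treated next.

\smallskip\noindent\emph{Step 4: the terms $\cB_C$ and $\cB_J$.} These contain $\xi^{(l)}$ itself, which is exponentially large. Since their sum is Hermitian, we can always put the finer shell in the second argument:
\begin{equation}\label{order}
(\cB_J+\cB_C)(\xi,\xi)=\mathrm{Re}\sum_l(\cB_J+\cB_C)(\zeta^{(l)},\xi^{(l)}),\qquad\zeta^{(l)}=\xi^{(l)}+2\sum_{l'>l}\xi^{(l')}.
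\end{equation}
For $l=\infty$ the term $\cB_J$ vanishes, because $[X,X]=0$. The term $\cB_C$ is at most $\beta^C|q|^{-2}e^{-2\beta(t_{k+1}-\eta)}$, which tends to zero.

For finite $l$, \eqref{kernel} and the slowness of the coefficients give $\|\Lie_0\zeta^{(l)}\|_4\le C_h2^{-l}$. So the terms $\cB_C$ in \eqref{order} add up to at most
\[
C_h\beta^{-1}\sum_j\sum_{l\in I_j}\|2^{-l}\cK^{(l)}B_j\|_2\le C_h\beta^{-1/2}.
\]
Here we used the Cauchy--Schwarz inequality over the $O(\beta)$ shells, and their bounded overlap.

In $\cB_J$, for $l\in I_j$, both entries of the commutator have spectrum in $|p|\le3\cdot2^{-l}$. So \eqref{Jloc} applies. We drop $2^{-l}\nabla\xi^{(l)}$, which is negligible. By \eqref{grad}, $|\nabla\zeta^{(l)}-2a^{j+1}|\le C\mathsf M_j|a^{j+1}|$ up to a negligible error. Replacing $\nabla\zeta^{(l)}$ by $2a^{j+1}$ for all $l\in I_j$ therefore costs at most
\[
C\lim\la|a^{j+1}|^2\,\mathsf J_j\mathsf S_j\mathsf M_j\ra\le Ch^{3/2}\,\E|a^{j+1}|^2,
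\]
by \eqref{weighted}. What remains is
\[
2\sum_{\mu,\nu}\big\la J_\mu\big([a^{j+1}_\mu,\Lambda_j(\cK_{j,\nu}B_j)a^{j+1}_\nu]\big)\big\ra.
\]
By \eqref{W} its limit is the expectation of the first term of \eqref{Hdef} at $a=a^{j+1}$.

\smallskip\noindent\emph{Step 5: the term $\cB_I$.} Consider the norm $(\sum_y\|\cdot\|_\infty^2)^{1/2}$. Up to an error that is exponentially small in this norm,
\[
\Lie_y^Y\xi=\sum_{j<k}\sum_\nu\check\cK_{j,\nu}(-y)\,\Lambda_j(N_j^Y(y))\,a_\nu^{j+1}.
\]
Indeed, the derivatives of $\chi$, $\Lambda_j$ and $a^{j+1}$ contribute at most $\beta^Ce^{-\eta\beta}$ by \eqref{slow}. By \eqref{kernel}, the kernel $\check\cK_j$ is almost constant over the dependence range of $B_j$.

We insert this into $\cB_I$. By \eqref{kernel}, $\sum_y|\check\cK^{(l)}(-y)||\check\cK^{(l')}(y)|\le C2^{-|l-l'|}$, so products of different bands tend to zero. Within the band $j$ we may replace $e^{iqy}$ by $1$ and evaluate all slow coefficients at the origin. There remains the sum over $y$ against
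\[
\mathsf k_{\mu\nu}(y)=\beta^{-1}\check\cK_{j,\mu}(y)\check\cK_{j,\nu}(-y).
\]
By Plancherel's theorem and \eqref{log},
\[
\|\mathsf k_{\mu\nu}\|_{\ell^1}\le Ch,\qquad\lim\sum_y\mathsf k_{\mu\nu}(y)=-\tfrac12\tilde\tau\,\delta_{\mu\nu}.
\]
The Fourier transform of $\mathsf k_{\mu\nu}$ is supported in $|p|\le4e^{-\beta(t_j+2\eta)}$. So \eqref{N} allows us to replace first $N_j^Y(y)$ by $YB_j(y)$, and then $N_j^Y(0)$ by $YB_j$. The contribution of the band becomes
\[
\sum_{\mu,\nu,b,c}\sum_y\mathsf k_{\mu\nu}(y)\Big\la\big(\Lambda_j(X_cB_j(y))a^{j+1}_\nu\big)^b\,\big(\Lambda_j(X_bB_j)a^{j+1}_\mu\big)^c\Big\ra.
\]
Now replace $B_j$ in both places by the $j$-slow representative of $B_{j+1}$. Slow factors can be moved between $0$ and $y$. So by the Cauchy--Schwarz inequality and \eqref{moment}, the limiting error is at most $Ch^{3/2}\E|a^{j+1}|^2$. By the cyclicity of the trace, the main term tends to $-\frac12\tilde\tau\sum_\mu\E\tr(\ell^2_{a_\mu^{j+1}})$. This is the second term of \eqref{Hdef}, up to $O(h^2)\E|a^{j+1}|^2$.

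If $C_3$ is large enough, Steps 4 and 5 prove \eqref{cost}. Since the sequence $q_\beta$ was arbitrary, we have uniformly on the support of $\psi_k$
\begin{equation}\label{cost2}
\cB(\xi,\xi)\le\E\big[\chi^2Q_k(|q|^{-1}q\otimes X)\big]+o(1).
\end{equation}

\smallskip\noindent\emph{Step 6: conclusion.} Take $F=\chi\,u\cdot B_k$. For finite $l$ the family $|q|\xi^{(l)}$ is negligible. Using the equivariance and the dependence range of $B_k$, we get uniformly in $q$
\[
i|q|\sum_y\la\xi_y\cdot\Lie_yF\ra=\la\chi^2\,u\cdot XB_k\ra+\varepsilon(q)+o(1),\qquad\varepsilon(q)=\sum_ye^{iqy}\la u\cdot B_k\;\chi(y)\Lie_y^X\chi\ra.
\]
Plancherel's theorem and \eqref{slow} give $\int|\varepsilon(q)|^2\psi_k(q)^2|q|^{-2}dq\le\beta^Ce^{-2\eta\beta}$. By \eqref{mermin-eq}, for almost every $q$,
\[
2\la\chi^2\,u\cdot XB_k\ra\le\cB(\xi,\xi)+\beta|q|^2\hat G_F(q)+2|\varepsilon(q)|+o(1).
\]
Multiply by $\kappa(q/|q|)\psi_k(q)^2/(4\pi^2\beta|q|^2)$ and integrate. The term with $\varepsilon$ tends to zero. The term with $\hat G_F$ is at most $\la(\psi_kF)(\kappa\psi_kF)\ra$, and $\chi$ commutes with these multipliers in the limit. By \eqref{log} and \eqref{cost2},
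\[
\E\Big[\chi^2\Big(\tilde\tau\!\int\!\kappa(\theta)Q_k(\theta\otimes X)\,d\theta-2\tilde\tau\bar\kappa\,u\cdot XB_k+(u\cdot\psi_kB_k)(u\cdot\kappa\psi_kB_k)\Big)\Big]\ge0.
\]
By approximation this holds for all bounded $\F_{t_{k+1}}$-measurable $\chi$. We obtain \eqref{CR} for a countable dense set of $(X,u)$, and hence for all of them. Proposition \ref{P-lower} is proved.\qed

\subsection{The main result}\label{final}

\begin{proof}[Proof of Theorem \ref{main}]
Let $f$ be smooth. By Theorem \ref{flow} and \eqref{heat}, for $i\le j<K$,
\[
E_{t_{j+1}}(P_{t_i,t_j}f)(B_j)=(P_{t_i,t_{j+1}}f)(B_{j+1})+O(h^{3/2}).
\]
Summing over at most $T/h$ steps gives
\begin{equation}\label{sum}
E_{t_j}f(B_i)=(P_{t_i,t_j}f)(B_j)+O(\sqrt h),\qquad i\le j\le K,
\end{equation}
uniformly for $f$ in bounded subsets of $C^\infty(M)$.

By Lemma \ref{regular}, $V_t^\beta$ represents $V_t:=E_tZ_t(U(0))$. This variable does not depend on $h$, and it is continuous in $t$ in $L^2$. Regard $B_j$ again as a point of $M\subset\R^D$. Then \eqref{sum} with $i=0$ and $f=Z_{t_j}$ gives $V_{t_j}=B_j+O(\sqrt h)$. Let $h\to0$ with $t_i\to s$ and $t_j\to t$. We conclude that $V_t\in M$ and
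\[
E_tf(V_s)=(P_{s,t}f)(V_t),\qquad0\le s\le t\le T.
\]
This extends to continuous $f$, and $T<T_*$ was arbitrary. With Lemma \ref{regular}(c) it proves (b). It also proves \eqref{BM}, since $V_u$ is $\F_t$-measurable for $u\ge t$. The law of $V_t$ is $G$-invariant, so it is $dm$. This proves (a).

For (c), we may assume by polarization and approximation that $f=f'$ is a polynomial. By lattice symmetry we may assume that $x=x_\beta$ satisfies $x_2\ge|x_1|$. Put $A=f(U(0))$ and $F=[A]$. Choose $0\le s<t<s'$, or $s=0$ if $t=0$. We have $\lambda^{x_2}(1-\lambda^y)\le y/x_2$ for $\lambda\in[0,1]$. So by \eqref{spectral}, averaging $A(x)$ over a vertical segment of length $\lceil e^{\beta s}\rceil$ changes $\la A\,A(x)\ra$ by $o(1)$. This average represents the shift by $x$ of $E_sF$. The variable $E_{s'}F$ is invariant under that shift. Hence
\[
\big|\lim\la A\,A(x)\ra-\|E_{s'}F\|_2^2\big|\le\|F\|_2\,\|E_sF-E_{s'}F\|_2.
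\]
Letting $s,s'\to t$ we get, for every $t\in[0,\infty)$,
\begin{equation}\label{twopoint}
\lim\la A\,A(x)\ra=\|E_tF\|_2^2.
\end{equation}
For $t<T_*$ the right side is $\int(P_{0,t}f)^2dm$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By \eqref{spectral}, the truncated two-point function at $ke_2$ is at most $Ce^{-k/\xi_\beta}$. For $k=\lceil e^{\beta t}\rceil$ and $t<T_*$ it has a positive limit, by Theorem \ref{main}(c) and the invertibility of $P_{0,t}$ on isotypic subspaces. So $\xi_\beta\ge c_te^{\beta t}$ for large $\beta$.

If $\Ric(g_0)=rg_0$, then $g_t=(1-rt/2\pi)g_0$ and $P_{0,t}f=(1-rt/2\pi)^{\lambda/2r}f$. This gives the formula for $t<T_*$. Identity \eqref{twopoint} extends to continuous $f$, and $\|E_tF\|_2$ is non-increasing in $t$. So the limit vanishes for $t\ge T_*$.
\end{proof}

\appendix
\section{Some technical lemmas}\label{app}

We prove the two estimates in \eqref{weighted}. In both, $\chi$ is a $j$-slow family.

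\begin{lemma}\label{A1}
$\lim\la|\chi|\mathsf J_j^2\ra\le Ch\,\E|\chi|$.
\end{lemma}

\begin{proof}
Let $Y$ be the average of $\mathsf J_j^2(x)$ over the square $\Box=\Box_{t_{j+1}-3\eta/2}$. By \eqref{slow}, $\chi$ varies negligibly over such a square. Since $\la\mathsf J_j^2\ra\le C$, it suffices to estimate $\la|\chi|Y\ra$.

The variable $Y$ is a non-negative quadratic form $J\cdot\mathsf QJ$ of finite rank in the currents. Its matrix has range in $\ell^1$ and satisfies
\[
\tr\mathsf Q\le C|I_j|\le Ch\beta,\qquad\|\mathsf Q\|\le C|\Box|^{-1}\sum_{l\in I_j}4^l\le Ce^{-\eta\beta}.
\]
Let $\mathsf g$ be a centred Gaussian vector with covariance $\mathsf Q$, and let $\mathsf E$ denote its expectation. By Lemma \ref{dia}, for large $\beta$,
\[
\la e^{\beta Y}\ra=\mathsf E\la e^{\sqrt{2\beta}\,\mathsf g\cdot J}\ra\le\mathsf E\,e^{2C|\mathsf g|^2}=\det(1-4C\mathsf Q)^{-1/2}\le e^{C'h\beta}.
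\]
Thus $(Y-C'h)_+\to0$ in $L^2$. The claim follows, since $\chi$ is bounded in $L^2$.
\end{proof}

\begin{lemma}\label{A2}
$\lim\la|\chi|(\mathsf S_j^4+\mathsf M_j^4)\ra\le C\,\E[|\chi||B_j-B_{j+1}|^4]$.
\end{lemma}

\begin{proof}
Regard $\mathsf S_j$ and $\mathsf M_j$ as sublinear operators applied to $B_j$. By \eqref{kernel}, $\mathsf S_j$ is a Littlewood--Paley square function. The partial sums of the $\psi^{(l')}$ telescope. Hence $\mathsf M_j$ is dominated by the Hardy--Littlewood maximal function of Calder\'on--Zygmund transforms. Both operators are therefore bounded on $\ell^4(\Z^2)$, uniformly in $\beta,h,j$ \cite{St70}. By transference they are bounded in $L^4$ on stationary fields.

The family $v=B_j-\Phi_{t_{j+1}-\eta}B_{j+1}$ represents $B_j-B_{j+1}$. For large $\beta$ the multipliers of the band $I_j$ annihilate its second term, so $\mathsf S_j=\mathsf S_j(v)$ and $\mathsf M_j=\mathsf M_j(v)$. We have $\big||\chi(x)|^{1/4}-|\chi|^{1/4}\big|\le|\chi(x)-\chi|^{1/4}$. So \eqref{kernel} and \eqref{slow} show that $|\chi|^{1/4}\mathsf S_j(v)-\mathsf S_j(|\chi|^{1/4}v)$ is negligible, and likewise for $\mathsf M_j$. It remains to apply the $L^4$ bounds to $|\chi|^{1/4}v$.
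\end{proof}

\begin{thebibliography}{CDDR}
\small
\bibitem[AD21]{AD21} M.~Aizenman and H.~Duminil-Copin, \emph{Marginal triviality of the scaling limits of critical 4D Ising and $\phi^4_4$ models}, Ann. of Math. 194 (2021), 163--235.
\bibitem[ACT08]{ACT08} M.~Arnaudon, K.~A.~Coulibaly and A.~Thalmaier, \emph{Brownian motion with respect to a metric depending on time; definition, existence and applications to Ricci flow}, C. R. Math. Acad. Sci. Paris 346 (2008), 773--778.
\bibitem[AGS25]{AGS25} J.~Aru, C.~Garban and A.~Sep\'ulveda, \emph{Percolation for 2D classical Heisenberg model and exit sets of vector valued GFF}, Commun. Math. Phys. 406 (2025), 37.
\bibitem[Ba85]{Ba85} T.~Ba{\l}aban, \emph{The variational problem and background fields in renormalization group method for lattice gauge theories}, Commun. Math. Phys. 102 (1985), 277--309.
\bibitem[BZ76]{BZ76} E.~Br\'ezin and J.~Zinn-Justin, \emph{Spontaneous breakdown of continuous symmetries near two dimensions}, Phys. Rev. B 14 (1976), 3110--3120.
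\bibitem[BFS79]{BFS79} D.~Brydges, J.~Fr\"ohlich and E.~Seiler, \emph{On the construction of quantized gauge fields. I}, Ann. Phys. 121 (1979), 227--284.
\bibitem[CDDR]{CDDR} M.~Carfora, C.~Dappiaggi, N.~Drago and P.~Rinaldi, \emph{Ricci flow from the renormalization of nonlinear sigma models in the framework of Euclidean algebraic quantum field theory}, arXiv:1809.07652.
\bibitem[CW77]{CW77} R.~R.~Coifman and G.~Weiss, \emph{Transference methods in analysis}, Amer. Math. Soc., 1977.
\bibitem[DHY26]{DHY26} J.~Ding, F.~Huang and P.~Yang, \emph{Exponential decay for the two-dimensional Heisenberg model}, arXiv:2611.04908.
\bibitem[DST24]{DST24} W.~Dybalski, A.~Stottmeister and Y.~Tanimoto, \emph{The Ba{\l}aban variational problem in the non-linear sigma model}, arXiv:2403.09800.
\bibitem[Fr85]{Fr85} D.~Friedan, \emph{Nonlinear models in $2+\epsilon$ dimensions}, Phys. Rev. Lett. 45 (1980), 1057--1060; Ann. Phys. 163 (1985), 318--419.
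\bibitem[FSS76]{FSS76} J.~Fr\"ohlich, B.~Simon and T.~Spencer, \emph{Infrared bounds, phase transitions and continuous symmetry breaking}, Commun. Math. Phys. 50 (1976), 79--95.
\bibitem[GK86]{GK86} K.~Gaw\k{e}dzki and A.~Kupiainen, \emph{Continuum limit of the hierarchical $O(N)$ non-linear $\sigma$-model}, Commun. Math. Phys. 106 (1986), 533--550.
\bibitem[GJ]{GJ} J.~Glimm and A.~Jaffe, \emph{Quantum physics. A functional integral point of view}, 2nd ed., Springer, 1987.
\bibitem[Go22]{Go22} A.~Goswami, \emph{The variational problem and background field in the renormalization group method for non-linear sigma models}, arXiv:2204.08252.
\bibitem[HN14]{HN14} H.-J.~Hein and A.~Naber, \emph{New logarithmic Sobolev inequalities and an $\epsilon$-regularity theorem for the Ricci flow}, Comm. Pure Appl. Math. 67 (2014), 1543--1561.
\bibitem[Me67]{Me67} N.~D.~Mermin, \emph{Absence of ordering in certain classical systems}, J. Math. Phys. 8 (1967), 1061--1064.
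\bibitem[MR89]{MR89} P.~K.~Mitter and T.~R.~Ramadas, \emph{The two-dimensional $O(N)$ nonlinear $\sigma$-model: renormalisation and effective actions}, Commun. Math. Phys. 122 (1989), 575--596.
\bibitem[Mo76]{Mo76} J.~D.~Moore, \emph{Equivariant embeddings of Riemannian homogeneous spaces}, Indiana Univ. Math. J. 25 (1976), 271--279.
\bibitem[OA1]{OA1} OpenAI, \emph{Exponential decay in two-dimensional classical $O(n)$ models}, preprint (2026), github.com/openai/math.
\bibitem[OA2]{OA2} OpenAI, \emph{Sharp mass bounds for the two-dimensional $O(4)$ model}, preprint (2026), github.com/openai/math.
\bibitem[OA3]{OA3} OpenAI, \emph{Exact mass asymptotics for the two-dimensional $O(4)$ lattice model}, preprint (2026), github.com/openai/math.
\bibitem[OA4]{OA4} OpenAI, \emph{The canonical massive continuum limit of the two-dimensional $O(3)$ model}, preprint (2026), github.com/openai/math.
\bibitem[Po75]{Po75} A.~M.~Polyakov, \emph{Interaction of Goldstone particles in two dimensions. Applications to ferromagnets and massive Yang--Mills fields}, Phys. Lett. B 59 (1975), 79--81.
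\bibitem[St70]{St70} E.~M.~Stein, \emph{Singular integrals and differentiability properties of functions}, Princeton University Press, 1970.
\end{thebibliography}

\end{document}
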